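# Uniform sampling of random solution manifolds in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Monte Carlo method for a solution manifold $M=\{x:\Psi(x)=0\}$ should spread its points evenly over $M$. We prove that this can be done in polynomial time in the standard model of random equations: $s\le d$ independent Gaussian homogeneous polynomials, of arbitrary degrees at least two, on the $d$-dimensional sphere. Given the equations, our algorithm draws a point whose law is within total variation distance $o(1)$ of the uniform law on $M$, with probability tending to one as $d\to\infty$. The result holds for every dimension of $M$. When $s=d$, the algorithm selects one of exponentially many isolated real zeros almost uniformly. The proof constructs a nearly measure-preserving flow from a Wiener chaos expansion.

## 1. Introduction

Let $\Psi=(\Psi_1,\dots,\Psi_s)$ be smooth functions on a $d$-dimensional space. Following Chen [5], we call
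$$M=\{x:\Psi(x)=0\}$$
the solution manifold and $\Psi$ its generator. Chen approximates $M$ by running gradient descent on $f=\Psi^T\Lambda\Psi$ from random starting points, and proves convergence from a neighborhood of $M$. This leaves a global question. Can one efficiently produce points on $M$ with a prescribed distribution, in particular the uniform one? The following examples show where the question arises.

**Example 1 (Constrained posteriors).** A posterior on $M$ can be represented by weighting uniform points by prior times likelihood. The law of the gradient descent output is unknown, so [5, Appendix A] corrects for it by kernel density estimation. This becomes infeasible as $d-s$ grows.

**Example 2 (Random constraints).** Let $M$ be cut out of the $d$-sphere by $s$ Gaussian quadratic forms. Its expected volume is $2^{s/2}$ times that of a unit sphere of the same dimension [16, 18]. When $s$ is proportional to $d$, a point cloud of polynomial size can only be a sample from $M$, and its usefulness depends on its law.

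**Example 3 (Real zeros).** If $s=d$ in Example 2, then $M$ is typically a finite set of exponential size. A local Markov chain on $M$ cannot move.

Markov chains on manifolds [6, 19] have the correct stationary law, but they need a starting point and have no general mixing bound. The slicing method of [4] is exact but computes all solutions of a square system. Over $\mathbb C$, the homotopy of Beltrán and Pardo [3] returns an equidistributed zero of a random system in average polynomial time. Over $\mathbb R$, solution paths can end and that method fails.

The closest work in the real model is by Montanari and Subag [13]. They find one solution in polynomial time when $s\le d-A\sqrt{d\log d}$ for a constant $A$, or when the largest degree is at least about $d^2$. They make no claim about its distribution. Simulated annealing is known to sample spherical spin glasses at high temperature [9]. Our target is a zero-temperature law, up to the largest number of equations that can be satisfied.

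*Main results.* We prove the following under the model (K) of Section 2.

1. **Sampling theorem.** For all $s\le d$ and all degrees at least two, a polynomial-time algorithm draws a point whose conditional law given $\Psi$ has expected total variation distance $O((\log d)^{-c})$ from the uniform law on $M$ (Theorem 6).
2. **Transport theorem.** Tightening a group of equations changes the relevant measure by a divergence plus a small error. The errors are summable until only $(p\log d)^{1/10}$ dimensions remain, where $p$ is the largest degree (Theorem 3).
3. **Annealing theorem.** A weighted Metropolis chain on $\Psi^T\Lambda\Psi$ stays near equilibrium when the entries of $\Lambda$ increase in a suitable order (Theorem 4).
4. **Rounding theorem.** A rejection step and a Newton-type iteration remove the remaining dimensions and give almost all zeros almost equal mass (Theorem 5).

The first result is the goal and the second is the main new tool. Several ingredients are borrowed. Planted measures are used as in [1, 7], importance weights as in [15], and Gaussian splitting as in [12]. Writing a function as a divergence plus a small error, with a grading by chaos degree, comes from homogenization theory [8, 10, 11].

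*Outline.* Section 2 describes the model. Section 3 presents and analyzes the algorithm. Section 4 gives applications and Section 5 discusses limitations. The proofs are in the Appendix.

*Notations.* We write $\sigma$ for the uniform probability on $\mathbb S^d\subset\mathbb R^{d+1}$, $\nabla$ for the spherical gradient, and $|\cdot|$ for the Euclidean norm. The operator and Frobenius norms are $\|\cdot\|_{op}$ and $\|\cdot\|_F$. For a signed measure $\nu$, we write $\nu(g)=\int g\,d\nu$ and $\|\nu\|_{TV}=\sup_{|g|\le1}\nu(g)$. A chi variable with $n$ degrees of freedom is denoted by $\chi_n$. The letter $C$ denotes absolute constants. Throughout, $d$ exceeds a sufficiently large absolute constant.

## 2. Random solution manifold and its geometry

### 2.1 Assumptions

We use the Kostlan–Shub–Smale model.

**(K)** For $1\le i\le s\le d$ and $x=(x_0,\dots,x_d)$,
$$\Psi_i(x)=\sum_{\alpha_0+\dots+\alpha_d=p_i}\xi_{i,\alpha}\Big(\frac{p_i!}{\alpha!}\Big)^{1/2}x^\alpha,\qquad p_i\ge2,$$
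where the $\xi_{i,\alpha}$ are independent standard normal variables.

The law $\mathbb P$ of $\Psi$ is rotation invariant. Let $p=\max_ip_i$, let $N$ be the number of coefficients, and let $M=\{x\in\mathbb S^d:\Psi(x)=0\}$. Almost surely $M$ is empty or a smooth manifold of dimension $d-s$. Let $\mathrm{vol}_M$ be its volume measure, which is counting measure when $s=d$. Let $U_\Psi$ be the normalized version, chosen arbitrarily if $M$ is empty.

We count arithmetic operations, comparisons, square roots, exponentials, logarithms, and normal or uniform random draws at unit cost.

We use one result on the size of $M$. By Subag [18, Theorem 2], uniformly in $s$ and the degrees,
$$\mathrm{Var}\big(\mathrm{vol}(M)/\mathbb E\,\mathrm{vol}(M)\big)\le Cd^{-1/2}.\tag{1}$$
Our aim is therefore to make the joint law of the input and output close to
$$\pi^*(d\Psi,dx)=\frac{\mathbb P(d\Psi)\,\mathrm{vol}_M(dx)}{\mathbb E\,\mathrm{vol}(M)}.$$

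### 2.2 Planted measures

The case $s<d$ will be reduced to $s=d$ by adding random equations, so assume $s=d$.

Let $J(x)$ be the $d\times d$ matrix with rows $p_i^{-1/2}\nabla\Psi_i(x)$, written in an orthonormal basis of $x^\perp$. Let $J_h$ consist of its first $h$ rows and put $Y_h=\mathrm{tr}(J_hJ_h^T)^{-1}$. Let $D_i$ be the distance from row $i$ to the span of the earlier rows, and define
$$\rho_j(x)=\prod_{i\le j}\frac{D_i}{\mathbb E\chi_{d-i+1}}\ \propto\ \det(J_jJ_j^T)^{1/2}.$$

Give equation $i$ a *stiffness* $\omega_i\ge p_i$. Set $\epsilon_i=(p_i/\omega_i)^{1/2}$, $\Lambda=\mathrm{diag}(\epsilon_i^{-2}-1)$ and $f=\Psi^T\Lambda\Psi$. The *planted measure* is
$$\pi_{\omega,j}(d\Psi,dx)=\Big(\prod_i\epsilon_i^{-1}\Big)\rho_j(x)\,e^{-f(x)/2}\,\mathbb P(d\Psi)\,\sigma(dx).$$
The factor $\rho_j$ is needed because $e^{-f/2}$ alone favors solutions with a small Jacobian.

**Lemma 1.** *The measure $\pi=\pi_{\omega,j}$ is a probability with the following properties.*

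*(a) The point $x$ has law $\sigma$. After rotating $x$ to $e_0$, three groups of variables are independent: the values $\Psi_i(x)$, which are independent $N(0,\epsilon_i^2)$; the matrix $J(x)$, which has density $\rho_j$ with respect to a standard Gaussian matrix; and the remaining coefficients, which are independent standard normal.*

*(b) If $j=d-K$ and $j\le j'\le d$, then $\pi\big((\rho_{j'}/\rho_j)^{3/2}\big)\le CK^{3/16}$ for $K\ge1$. Also $\pi_{\omega,0}(\rho_j^2)\le C\sqrt d$.*

*(c) If $j\le h=d-k$, $q\ge1$ and $k\ge8q$, then $\pi(Y_h^q)^{1/q}\le C_q\,h/k$.*

The next lemma is the geometric input. A vector that depends gently on the Jacobian cannot stay aligned with the tangent space.

**Lemma 2.** *Let $J_h$ be a standard Gaussian $h\times d$ matrix, let $k=d-h$, and let $P$ be the projection onto $\ker J_h$. For every smooth $\mathbb R^d$-valued function $v$ of $J_h$ and every integer $1\le q\le h$,*
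$$\mathbb E|Pv|^2\le\frac{2k}q\,\mathbb E|v|^2+\frac{2q}h\sum_{i,a}\mathbb E\Big|\frac{\partial v}{\partial J_{ia}}\Big|^2.$$

## 3. Monte Carlo approximation to random solution manifolds

Fix
$$L=p\log d,\qquad\Omega=d^{100},\qquad\kappa=\tfrac1{50},\qquad\lambda_k=d\,k^{-1-2\kappa},\qquad\eta=L^{-10}.$$
Let $k_0=\lceil L^{1/10}\rceil$ if $p\le d^2$, and $k_0=d$ otherwise.

A *Metropolis step* for $(\omega,j)$ proposes $y=(x+\theta Z)/|x+\theta Z|$, where $\theta=\Omega^{-3}$ and $Z\sim N(0,I_{d+1})$. It moves to $y$ with probability
$$\frac12\min\Big\{1,\ \frac{\rho_j(y)e^{-f(y)/2}}{\rho_j(x)e^{-f(x)/2}}\Big\}.$$

The routine Raise$(I,\lambda)$ repeats the following while $\ell^-=\min_{i\in I}\omega_i$ is less than $\lambda$.

- Let $B=\{i\in I:\omega_i=\ell^-\}$.
- Let $\ell$ be the smallest of $\lambda$, $e^{d^{-5}}\ell^-$, and the $\omega_i$ with $i\in I\setminus B$.
- Set $\omega_i=\ell$ for $i\in B$, and make $\Omega^7$ Metropolis steps.

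We call one repetition a *level*.

**Algorithm 1 (Weighted annealing).** All Metropolis steps use $j=d-K$.

1. Draw $x\sim\sigma$. Set $\omega_i=p_i$, $k=K=d$ and $W=1$.
2. While $k^{40000}\le K$: let $K'=\lceil K^{1/40}\rceil$, multiply $W$ by $\min\{K^{2/5},\rho_{d-K'}(x)/\rho_{d-K}(x)\}$, and set $K=K'$.
3. Call Raise$(\{d-k+1,\dots,d\},\lambda_k)$. If $k=k_0$, return $(x,W)$.
4. Let $k'=\max\{k_0,k-\lfloor k^{1-\kappa}\rfloor\}$. Call Raise$(\{d-k+1,\dots,d-k'\},\Omega)$. Set $k=k'$ and go to step 2.

We call the first $h=d-k$ equations *hard* and the others *soft*. Step 4 hardens a block of equations, while step 3 gradually tightens all the soft ones. The successive values of $\omega$, $k$ and $K$ are deterministic. If $p>d^2$, the algorithm just returns a uniform point.

**Algorithm 2 (Uniform manifold sampler).** Add independent quadratic forms from (K) until $s=d$. Let $\epsilon_i$ and $K$ have their final values from Algorithm 1, and let $k=k_0$, $h=d-k$. Repeat steps 1–3 until a trial is accepted. Report failure after $\lceil d^2L^{11k}\rceil$ trials.

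1. For $i\le h$ put $\tilde\Psi_i=\Psi_i$. For $i>h$ draw an independent copy $H_i$ of $\Psi_i$ and put
$$\tilde\Psi_i=\sqrt{1-\epsilon_i^2}\,\Psi_i+\epsilon_iH_i,\qquad G_i=\epsilon_i\Psi_i-\sqrt{1-\epsilon_i^2}\,H_i.$$
2. Run Algorithm 1 on $\tilde\Psi$ to obtain $(x,W)$.
3. With $\rho$ computed from $\Psi$, put
$$w=\prod_{i>h}\frac{\sqrt{2\pi}\,e^{G_i(x)^2/2}}{2\eta}1\{|\Psi_i(x)|\le\eta\epsilon_i\},$$
$$W^*=W\,\min\{w,L^{11k}\}\,\min\Big\{K^{2/5},\frac{\rho_d(x)}{\rho_{d-K}(x)}\Big\}.$$
Accept with probability $W^*/(dL^{11k})$.
4. For the accepted $x$, let $\Phi_i(y)=p_i^{-1/2}\Psi_i(x+y)$ on $x^\perp$. Starting at $y=0$, iterate
$$y\leftarrow y-J(x)^{-1}\Phi(y),\tag{2}$$
and output $(x+y)/|x+y|$.

The product of the factors $K^{2/5}$ over all values taken by $K$ is at most $d$, so step 3 specifies a valid probability.

### 3.1 Analysis of the flow

Assume $p\le d^2$. Consecutive values of $k$ differ by a factor of at most 2. Hence, after the update at any level, the following holds.

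**(S)** We have $p\le k^{10}$, $j=d-K\le h$ and $\ell\ge\max\{2,\lambda_k/4\}$. Hard equations have $\omega_i=\Omega$. Soft equations have $\omega_i\le\max\{p_i,\ell\}$, and all but at most $k^{1-\kappa}$ of them have $\omega_i\le\max\{p_i,\lambda_k\}$. The equations in $B$ are soft and have $\omega_i=\ell$.

To first order, a level changes the density of $\pi_{\omega,j}$ by a multiple of
$$\psi=\sum_{i\in B}\big(\Psi_i(x)^2/\epsilon_i^2-1\big).$$
Call $g(\Psi,x)$ *invariant* if it is unchanged when $\Psi$ and $x$ are rotated together.

**Theorem 3 (Transport theorem).** *Assume (K), (S) and $k\ge k_0$, and let $\pi=\pi_{\omega,j}$. Let $g$ be invariant and $C^1$ in $x$, with $|g|\le1$ and bounded gradient. Then*
$$|\pi(\psi g)|\le C\sqrt{\frac{|B|}\ell}\Big(\frac1k+\sqrt{\frac{pj}K}\Big)+Ck^{-10^5}+Cd^{-10}+C\,\pi(|\nabla g|^2)^{1/2}.$$

The idea is to write $\psi$ as the divergence of a field tangent to the level sets of the hard equations. In Taylor coordinates, differentiation along the sphere has a part that creates a tangent index and a part that destroys one. Creation can use any of $k$ directions, whereas destruction needs an index that is already present. Inverting the first part therefore leaves a remainder that is smaller by a power of $k$, and the procedure can be repeated. No connectivity of the level sets is needed.

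### 3.2 Analysis of the annealing algorithm

Define the weighted law of Algorithm 1 by $\nu(g)=\mathbb E[W g(\Psi,x)]$.

**Theorem 4 (Annealing theorem).** *Assume (K) with $s=d$. At the end of Algorithm 1, $K\ge k_0$ and*
$$\|\nu-\pi_{\omega,d-K}\|_{TV}\le K^{-0.45}.$$

The event required in step 3 of Algorithm 2 can be much rarer than this error. This is why step 1 holds back the randomness $G$. The annealing is independent of $G$, so its error cannot concentrate on that event.

### 3.3 Analysis of the sampler

Take the final $\omega$. Let $\mu$ be obtained from $\pi_{\omega,d}$ by replacing, in Lemma 1(a), the law of $\Psi_i(x)$ for $i>d-k_0$ with the uniform law on $[-\eta\epsilon_i,\eta\epsilon_i]$.

**Theorem 5 (Rounding theorem).** *There is a set of good pairs $(\Psi,x)$, of $\mu$-probability at least $1-C/\log d$, on which (2) converges to a representative of a point $X\in M$. After $n$ iterations the output is within $2^{-n}$ of $X$. The image under $(\Psi,x)\mapsto(\Psi,X)$ of $\mu$ restricted to good pairs is within $C/\log d$ of $\pi^*$ in total variation.*

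The *exact output* of Algorithm 2 is $X$ if it accepts a good pair, and a failure symbol otherwise. Let $Q_\Psi$ be its conditional law given the original $s$ equations.

**Theorem 6 (Sampling theorem).** *Assume (K). For all $1\le s\le d$ and all degrees $p_i\ge2$,*
$$\mathbb E\,\|Q_\Psi-U_\Psi\|_{TV}\le C(\log d)^{-1/800}.$$
*For $0<\varepsilon<1/2$, Algorithm 2 uses at most $N^C\log(1/\varepsilon)$ operations and, unless it fails, returns a point within $\varepsilon$ of its exact output.*

## 4. Statistical applications

### 4.1 Bayesian inference

Given $\Psi$, independent runs produce IID points $X_1,\dots,X_n$ from $Q_\Psi$. Suppose that a posterior has density proportional to $l:M\to[0,1]$ with respect to $U_\Psi$. Give failed runs weight zero and read $0/0$ as $0$.

**Corollary 7.** *For every $g$ with $|g|\le1$,*
$$\mathbb E\bigg[\Big|\frac{\sum_tl(X_t)g(X_t)}{\sum_tl(X_t)}-\frac{U_\Psi(lg)}{U_\Psi(l)}\Big|\ \bigg|\ \Psi\bigg]\le\frac{2\big(\|Q_\Psi-U_\Psi\|_{TV}+n^{-1/2}\big)}{U_\Psi(l)}.$$

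Thus, when $U_\Psi(l)$ is bounded below, the weighted point cloud of Example 1 is accurate without density estimation. The number of points needed does not grow with $d-s$.

### 4.2 Real zeros of square systems

For $s=d$, Theorem 6 is a real counterpart of the equidistribution property in [3]. All but a vanishing fraction of the real zeros are returned with probability $(1+o(1))/\#M$. In particular, typical zeros are computationally accessible.

As a by-product, a real zero is found in polynomial time with high probability. This is the form of the real version of Smale's 17th problem [17] studied in [13], including the range of $s$ and $p$ not covered there.

## 5. Discussion

**Scope.** The constants and the exponent of the running time are very large, so Theorem 6 is a complexity result and not a practical recommendation. Its error decays only as a power of $\log d$. We do not obtain arbitrary accuracy in total variation for a fixed system. We also do not prove that gradient descent from a random start is equidistributed.

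**Connections to other fields.** Theorem 3 resembles a weak Poincaré inequality [9], but it concerns only the function $\psi$ that annealing has to equilibrate. The proof never has to show that a chain mixes.

**Future work.** The proof uses that the hard equations take values near zero. For general non-homogeneous random equations there are barriers for Lipschitz algorithms [14], and it would be interesting to locate the sampling threshold there. Informative likelihoods and non-Gaussian generators also remain open.

## Appendix: Proofs

### Proof of Lemma 1

At $x=e_0$, the values and the entries of $J$ are themselves coefficients $\xi_{i,\alpha}$. The density of $\pi$ factorizes over the three groups, which gives (a).

For a standard Gaussian matrix, the $D_i\sim\chi_{d-i+1}$ are independent. Stirling's formula gives
$$\log\frac{\mathbb E\chi_n^q}{(\mathbb E\chi_n)^q}=\frac{q(q-1)}{4n}+O(n^{-2}).$$
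Summing with $q=3/2$ and with $q=2$ gives (b).

For (c), write $Y_h=\sum_{i\le h}\Delta_i^{-2}$, where $\Delta_i$ is the distance from row $i$ to the span of the other rows of $J_h$. Given those rows, the density of row $i$ with respect to the Gaussian law is either 1 or a chi variable divided by its mean. In both cases its $L^2$ norm is at most 2. Therefore
$$\pi(\Delta_i^{-2q})\le2(\mathbb E\chi_{k+1}^{-4q})^{1/2}\le C_qk^{-q},$$
and Minkowski's inequality finishes the proof. ∎

### Proof of Lemma 2

Let $S$ be a set of $q$ rows, and let $\bar v$ be the average of $v$ over those rows. Given the other rows, $\ker J_h$ is a uniform $k$-dimensional subspace of a fixed $(k+q)$-dimensional space. Thus $\mathbb E|P\bar v|^2\le\frac k{k+q}\mathbb E|v|^2$. The Gaussian Poincaré inequality gives
$$\mathbb E|v-\bar v|^2\le\sum_{i\in S}\sum_a\mathbb E|\partial v/\partial J_{ia}|^2.$$
Use $|Pv|^2\le2|P\bar v|^2+2|v-\bar v|^2$ and average over $S$. ∎

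### Proof of Theorem 3

**Step 1. Coordinates.** By invariance we put $x=e_0$ and regard invariant functions as functions of the coefficients $\xi_\tau$, where $\tau=(i,\alpha)$. The *order* of $\tau$ is $|\tau|=p_i-\alpha_0$. We write $i0$ for the index of order zero and $ia$, $1\le a\le d$, for those of order one. If $\alpha_0\ge1$, let $\tau+a$ be obtained by lowering $\alpha_0$ and raising $\alpha_a$ by one.

The rotation generator $x_0\,\partial/\partial x_a-x_a\,\partial/\partial x_0$ acts linearly on the coefficients. Consequently the $a$-th component of $\nabla g$ is $\mathsf D_ag$, where
$$\mathsf D_a=\sum_{\tau:\alpha_0\ge1}\sqrt{\alpha_0(\alpha_a+1)}\Big(\xi_{\tau+a}\frac\partial{\partial\xi_\tau}-\xi_\tau\frac\partial{\partial\xi_{\tau+a}}\Big).$$

Put $z_{i0}=\xi_{i0}/\epsilon_i$, and $z_\tau=\xi_\tau$ otherwise. These variables are independent standard normal under $\pi_{\omega,0}$. In this proof, inner products, adjoints and $\|\cdot\|$ refer to $L^2(\pi_{\omega,0})$, summed over components for vectors and arrays. Let $\partial_\tau=\partial/\partial z_\tau$, with adjoint $\partial_\tau^*=z_\tau-\partial_\tau$.

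There are three kinds of variables: the *hard values* $z_{i0}$ with $i\le h$, the entries of $J_h$, and all the others, which we call *free*. Let $\mathcal I$ be the set of indices with $\alpha_0\ge1$, excluding hard values. For $\tau\in\mathcal I$ define masses by
$$m_\tau=m'_\tau=\alpha_0\quad(|\tau|\ge1),\qquad m_{i0}=\omega_i,\qquad m'_{i0}=p_i\epsilon_i^2.$$
Then $m_\tau\ge1$, $m'_\tau\le m_\tau$ and $m'_\tau\le m_{\tau+a}+1$, where $m_\tau=0$ if $\alpha_0=0$.

For a function $\phi$ and an array $u=(u_\tau)_{\tau\in\mathcal I}$, set
$$(\mathsf d\phi)_\tau=\sqrt{m_\tau}\,\partial_\tau\phi,\qquad(\mathsf d'\phi)_\tau=\sqrt{m'_\tau}\,\partial_\tau\phi,\qquad\mathsf C_au=\sum_{\tau\in\mathcal I}\sqrt{\alpha_a+1}\,\partial^*_{\tau+a}u_\tau.$$
The index $\tau+a$ is always free, so $\mathsf C_a$ commutes with multiplication by functions of $J_h$ and with derivatives in $J_h$. Define
$$\mathsf U_a=\mathsf C_a\mathsf d,\qquad\mathsf U'_a=\mathsf C_a\mathsf d',\qquad\mathsf Z_a=\sum_{i>h}c_i\,\partial_{ia}\partial_{i0},$$
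where $c_i=\sqrt{p_i}(\epsilon_i^{-1}-\epsilon_i)\in[0,\sqrt{\omega_i}]$. Substituting $z_\tau=\partial_\tau+\partial_\tau^*$ gives
$$\mathsf D_a=\mathsf U_a-(\mathsf U'_a)^*+\mathsf Z_a+\sum_{i\le h}\sqrt{p_i}\big(\epsilon_i^{-1}z_{ia}\partial_{i0}-\epsilon_iz_{i0}\partial_{ia}\big).\tag{3}$$

For a vector field $V$, write $\mathsf D^*V=\sum_a\mathsf D_a^*V_a$, and define $\mathsf U^*V$, $\mathsf U'V$ and $\mathsf Z^*V$ likewise. If $J_hV=0$ and $V$ does not depend on the hard values, then (3) yields
$$\mathsf D^*V=\mathsf U^*V-\mathsf U'V+\mathsf Z^*V+e_2,\qquad e_2=\sum_{i\le h}\sqrt{p_i}\,\epsilon_iz_{i0}\sum_a\partial_{ia}V_a.\tag{4}$$

Let $\mathcal L=\mathsf d^*\mathsf d$, let $\Pi$ be the projection onto its kernel, and put $\|\phi\|_r=\|(1+\mathcal L)^{r/2}\phi\|$. These are Sobolev norms. The operator $\mathcal L$ is diagonal in the Hermite basis, and its nonzero eigenvalues are at least 1.

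Give $z_\tau$ degree $1+|\tau|$. Let $\mathcal F_n$ consist of the polynomials of degree at most $n$ in the free variables whose coefficients are smooth functions of $J_h$, with all derivatives of polynomial growth. An array has degree at most $n$ if its entries lie in $\mathcal F_n$ and vanish for $|\tau|>n$. By Mehler's formula, $\Pi$, $(1+\mathcal L)^{-1}$ and $\mathcal L^{-1}(1-\Pi)$ preserve $\mathcal F_n$. The operators $\mathsf d,\mathsf d',\mathsf C_a,\mathsf Z_a$ and their adjoints send degree $n$ to a degree bounded in terms of $n$ alone.

We apply only a bounded number of operators, so all degrees below are bounded by an absolute constant. The Hermite expansion then gives
$$\sum_{\tau\text{ free}}(1+|\tau|)\|\partial_\tau\phi\|^2\le C\|\phi\|^2.\tag{5}$$

**Step 2. Operator estimates.** The estimates (5)–(8) also hold conditionally on $J_h$. First,
$$\sum_a\|\mathsf C_a^*\phi\|^2=\sum_{\tau\text{ free}}|\tau|\,\|\partial_\tau\phi\|^2\le C\|\phi\|^2,\qquad\Big\|\sum_a\mathsf C_au^a\Big\|^2\le C\sum_a\|u^a\|^2,\tag{6}$$
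where the second bound is dual to the first.

Next, for a symmetric $d\times d$ matrix $T$, we claim that
$$\sum_{a,b}T_{ab}\mathsf C_a^*\mathsf C_b=\mathrm{tr}\,T+\mathsf X(T),\qquad\|\mathsf X(T)u\|\le C\|T\|_{op}\|u\|.\tag{7}$$
The relation $\partial_\tau\partial^*_{\tau'}=\partial^*_{\tau'}\partial_\tau+1\{\tau=\tau'\}$ gives
$$\begin{aligned}\langle\mathsf C_av,\mathsf C_bu\rangle={}&\delta_{ab}\langle v,u\rangle+\sum_\tau\big\langle\sqrt{\alpha_b+1}\,v_{\tau+b},\sqrt{\alpha_a+1}\,u_{\tau+a}\big\rangle\\&+\sum_{\tau,\tau'\in\mathcal I}\big\langle(\mathsf C_b^*v_\tau)_{\tau'},(\mathsf C_a^*u_{\tau'})_\tau\big\rangle.\end{aligned}$$
In the first sum $\tau$ may be a hard value, and arrays are extended by zero outside $\mathcal I$. Each of the two sums has the form $\langle v^b,u^a\rangle$ with $\sum_a\|u^a\|^2\le C\|u\|^2$ and $\sum_b\|v^b\|^2\le C\|v\|^2$. For the first sum this holds because the orders are bounded, and for the second it follows from (6). Summing against $T_{ab}$ proves (7). Applying (7) to $T^2$ shows that the vector $T\mathsf Cu=(\sum_bT_{ab}\mathsf C_bu)_a$ satisfies
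$$\|T\mathsf Cu\|\le C\|T\|_F\|u\|.\tag{8}$$

The same commutation relation and the Cauchy–Schwarz inequality give
$$\|\mathsf d^*u\|^2\le\sum_\tau\big(m_\tau\|u_\tau\|^2+\|\mathsf du_\tau\|^2\big),\tag{9}$$
and likewise with primes. Apply the primed version to $u=\mathsf C_a^*\phi$ and use $m'_\tau\le m_{\tau+a}+1$. With (5), this gives
$$\sum_a\|(\mathsf U'_a)^*\phi\|^2\le\sum_{\tau\text{ free}}|\tau|\big((m_\tau+1)\|\partial_\tau\phi\|^2+\|\mathsf d\partial_\tau\phi\|^2\big)\le C\|\phi\|_1^2.$$
By duality and by (6), respectively,
$$\|\mathsf U'V\|_{-1}\le C\|V\|,\qquad\|\mathsf U'V\|\le C\|V\|_1.\tag{10}$$

Finally, with $P$ the projection onto $\ker J_h$, we claim that
$$\|P\mathsf Z\phi\|^2\le Ck^{1-\kappa}\|\phi\|_1^2.\tag{11}$$
Write $\mathsf Z\phi=\sum_{i>h}c_iv^i$, where $v^i=(\partial_{ia}\partial_{i0}\phi)_a$. By (5), both $\sum_i\omega_i\|v^i\|^2$ and $\sum_i\|\mathsf dv^i\|^2$ are at most $C\|\phi\|_1^2$. By Cauchy–Schwarz, the at most $k^{1-\kappa}$ exceptional equations in (S) contribute at most $Ck^{1-\kappa}\|\phi\|_1^2$.

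Every other equation with $c_i\ne0$ has $2<\omega_i\le\lambda_k$. If there is one, then $k^{1+2\kappa}<d/2\le h$, so Lemma 2 applies with $q=\lceil k^{1+\kappa}\rceil$. These equations contribute at most
$$k\sum_i\omega_i\|Pv^i\|^2\le k\Big(\frac{2k}q\sum_i\omega_i\|v^i\|^2+\frac{2q\lambda_k}h\sum_i\|\mathsf dv^i\|^2\Big)\le Ck^{1-\kappa}\|\phi\|_1^2.$$
This proves (11).

**Step 3. One correction.** Let $\zeta=\zeta_0(Y_h/d)$, where $\zeta_0$ is a fixed smooth function with values in $[0,1]$, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put $T=\zeta P$ and $\Theta=k^{13}\ell$. Direct differentiation gives
$$\sum_{i\le h,\,a}\|\partial_{ia}P\|_F^2=2kY_h,\qquad\sum_{i\le h,\,a}(\partial_{ia}Y_h)^2\le4Y_h^3.$$
By (S), we therefore have the pointwise bounds
$$|\mathsf d\zeta|^2+\sum_\tau m_\tau\|\partial_\tau T\|_F^2\le Cpkd\le C\Theta,\qquad m_\tau\le\Theta,\qquad\sum_ic_i^2\le\Theta.\tag{12}$$
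Define $\|\phi\|_*=\|\phi\|+\sqrt\Theta\,\|\phi\|_{-1}$.

Given $\phi$, set
$$F=k^{-1}\mathcal L^{-1}(1-\Pi)\phi,\qquad V=T\mathsf C\mathsf dF,\qquad u=\mathsf X(T)\mathsf dF.$$
Then $J_hV=0$. By (7), $\mathsf U^*V=k\,\mathsf d^*(\zeta\,\mathsf dF)+\mathsf d^*u$. Hence (4) becomes
$$\phi=\mathsf D^*V+\Pi\phi+\mathcal S\phi+\mathcal K\phi+e_1-e_2,\tag{13}$$
where
$$\mathcal S\phi=\mathsf U'V-\mathsf d^*u,\qquad\mathcal K\phi=-\mathsf Z^*V,\qquad e_1=k(1-\zeta)\mathcal LF+k\,\mathsf d\zeta\cdot\mathsf dF.$$

We have $\|F\|_{r+2}\le2k^{-1}\|\phi\|_r$. By (8) and (7),
$$\|V\|\le Ck^{-1/2}\|\phi\|_{-1},\qquad\|u\|\le Ck^{-1}\|\phi\|_{-1}.\tag{14}$$
Now use (10), the bound $\|\mathsf d^*u\|_{-1}\le\|u\|$, and the dual form of (11), noting that $V=PV$. This gives
$$\|\mathcal S\phi\|_{-1}\le Ck^{-1/2}\|\phi\|_{-1},\qquad\|\mathcal K\phi\|_{-1}\le Ck^{-\kappa/2}\|\phi\|_{-1}.\tag{15}$$

We also need $L^2$ bounds. By (5) and (12), derivatives in the free variables contribute at most $C\Theta\|V\|^2$ to $\|\mathsf dV\|^2$. For an entry $\tau$ of $J_h$,
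$$\partial_\tau V=(\partial_\tau T)\mathsf C\mathsf dF+T\mathsf C\,\partial_\tau\mathsf dF.$$
Moreover $\sum_\tau m_\tau\|\partial_\tau\mathsf dF\|^2\le\|\mathcal LF\|^2$. Thus (8) and (12) give
$$\|V\|_1^2\le Ck\big(\Theta\|F\|_1^2+\|F\|_2^2\big)\le Ck^{-1}\|\phi\|_*^2.$$
The same argument applies to $u$, because $\mathsf X(T)$ is linear in $T$ and acts only on array indices and free variables. With (7) and (9), it gives $\|\mathsf d^*u\|\le Ck^{-1}\|\phi\|_*$. Also, (5), (12) and duality give $\|\mathsf Z^*V\|\le C\sqrt\Theta\|V\|$. Together with (10) and (15), these bounds show that
$$\|(\mathcal S+\mathcal K)\phi\|_*\le Ck^{-\kappa/2}\|\phi\|_*.\tag{16}$$

The error $e_1$ vanishes unless $Y_h\ge d$. Since the hard values are independent of $V$,
$$\|e_1\|\le C\|\phi\|_*,\qquad\|e_2\|\le p\sqrt{d/\Omega}\,\|V\|_1\le Cd^{-47}\|\phi\|_*.\tag{17}$$

**Step 4. Iteration.** Let $\varrho=\rho_j^{1/2}$. This is a function of $J_h$ that is smooth on the support of $\zeta$, and $\|\varrho\|=1$. Put $\phi_0=\zeta\varrho\psi$ and $\phi_{n+1}=(\mathcal S+\mathcal K)\phi_n$. Since $\mathcal L\psi=2\ell\psi$ and $\psi$ does not involve $J_h$,
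$$\|\phi_0\|_{-1}\le\sqrt{|B|/\ell},\qquad\|\phi_0\|_*\le Ck^7.$$
Sum (13) over $n<n_0=100(10^5+7)$. We obtain
$$\phi_0=\mathsf D^*\bar V+\sum_{n<n_0}\Pi\phi_n+\phi_{n_0}+\bar e_1-\bar e_2,\tag{18}$$
where bars denote sums. By (14)–(17),
$$\|\bar V\|\le C\sqrt{\frac{|B|}{k\ell}},\qquad\|\phi_{n_0}\|\le Ck^{-10^5},\qquad\|\bar e_1\|\le Ck^7,\qquad\|\bar e_2\|\le Cd^{-40}.$$

To bound $\Pi\phi_n$, define the *charge* of a Hermite component as its eigenvalue under $\sum\alpha_0\,\partial_\tau^*\partial_\tau$, where the sum runs over all indices of soft equations. Charge is preserved by functions of $\mathcal L$, by multiplication by functions of $J_h$, and by $\mathsf d^*\zeta\mathsf d$. The operators $\mathsf U_a$ and $\mathsf U'_a$ lower it by at most one, and $\mathsf U_a^*$ does not lower it. The terms of $\mathsf Z_a^*$ raise it by $2p_i-1$.

Since $\mathsf d^*u=\mathsf U^*V-k\mathsf d^*(\zeta\mathsf dF)$, it follows that $\mathcal S$ lowers charge by at most two and $\mathcal K$ does not lower it. All components of $\phi_0$ have charge at least $2\min_ip_i\ge4$, whereas the range of $\Pi$ has charge zero.

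Expand $\phi_n$ into words in $\mathcal S$ and $\mathcal K$. Only words containing $\mathcal S$ at least twice survive $\Pi$. Since $\|\Pi\phi\|\le\|\phi\|_{-1}$, (15) gives
$$\sum_{n<n_0}\|\Pi\phi_n\|\le Ck^{-1}\sqrt{|B|/\ell}.$$

**Step 5. Testing against $g$.** We have
$$\pi(\psi g)=\langle\phi_0,\varrho g\rangle+\pi((1-\zeta)\psi g),\qquad\|\varrho g\|\le1.$$
By Lemma 1(c), $\pi(Y_h\ge d)\le C_qk^{-q}$ for every fixed $q$. By Cauchy–Schwarz, both $\pi((1-\zeta)\psi g)$ and $\langle\bar e_1,\varrho g\rangle$ are therefore $O(k^{-10^5})$. Step 4 bounds all other terms of (18) except the divergence.

For the divergence, integration by parts along the rotation flows gives
$$\langle\mathsf D^*\bar V,\varrho g\rangle=\langle\bar V,\varrho\,\mathsf Dg\rangle+\langle\bar V,g\,P\mathsf D\varrho\rangle.$$
The first term is at most $C\pi(|\nabla g|^2)^{1/2}$ in absolute value.

The gradient of $\log\rho_j$ in $J_j$ is $(J_jJ_j^T)^{-1}J_j$. Its squared norm is $Y_j$, and its rows are annihilated by $P$. Hence (3) gives $P\mathsf D\varrho=P\mathsf C\mathsf d\varrho$. By (8) and Lemma 1(c),
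$$\|P\mathsf D\varrho\|^2\le Ckp\,\pi(Y_j)\le Ckpj/K.$$
The second term is thus at most $C\sqrt{|B|/\ell}\sqrt{pj/K}$ in absolute value. ∎

### Proof of Theorem 4

If $p>d^2$, then $\nu=\pi_{\omega,0}$ and there is nothing to prove. Assume $p\le d^2$. Note that $K\ge k\ge k_0$ throughout.

**Step 1. One level.** Let $\pi^-$ and $\pi$ be the planted measures before and after a level. Let $\delta=\log(\ell/\ell^-)\le d^{-5}$, and let $\mathcal M$ be the Metropolis kernel. We claim that
$$\|\pi^-\mathcal M^{\Omega^7}-\pi\|_{TV}\le C\delta\bigg[\sqrt{\frac k\ell}\Big(\frac1k+\sqrt{\frac{pj}K}\Big)+k^{-10^5}+d^{-3}\bigg].\tag{19}$$

Both measures are rotation invariant, so it suffices to test against an invariant $g_0$ with $|g_0|\le1$. Put $g=\mathcal M^{\Omega^7}g_0$. We must bound $\pi^-(g)-\pi(g)$. The density ratio is
$$\frac{d\pi^-}{d\pi}=\prod_{i\in B}\exp\Big(-\frac\delta2+\frac{1-e^{-\delta}}2\,\frac{\Psi_i(x)^2}{\epsilon_i^2}\Big).$$
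It equals $1+\delta\psi/2$ up to an error $O(\delta^2d^2)$ in $L^1(\pi)$. It remains to bound $\pi(\psi g)$.

The proposal is symmetric, so $\mathcal M$ is reversible for $\pi$. It is lazy, so its spectrum lies in $[0,1]$. Hence $\pi(g(1-\mathcal M)g)\le\Omega^{-7}$.

Draw $(\Psi,x)\sim\pi$ and a proposal $y$. View the rows of $J_j$ as vectors in $\mathbb R^{d+1}$, and set
$$\Xi=|f(y)-f(x)|+d\,Y_j(x)^{1/2}\|J_j(y)-J_j(x)\|_F.$$
If $\Xi\le1/2$, perturbation of singular values gives $\rho_j(y)/\rho_j(x)\ge(1-\frac1{2d})^d\ge\frac12$. The move is then accepted with probability at least $1/6$.

Under $\pi_{\omega,0}$ and given $x,y$, the field $\Psi$ is centered Gaussian with covariance at most that under $\mathbb P$. The increments of $\Psi_i$ and $\nabla\Psi_i$ from $x$ to $y$ therefore have $L^{16}$ norms at most $Cd^3|y-x|$. By Lemma 1(b,c) and Hölder's inequality,
$$\mathbb E\,\Xi^4\le Cd\,(d^6\Omega\theta)^4\le C\Omega^{-7}.$$
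Splitting according to whether $\Xi\le1/2$, we conclude that $\mathbb E(g(y)-g(x))^2\le C\Omega^{-7}$.

Let $\bar g(\Psi,x)=\mathbb E_Z\,g(\Psi,y)$. This function is invariant and smooth in $x$. Its Euclidean gradient is $\theta^{-1}\mathbb E_Z[Z(g(y)-g(x))]$, which is bounded. Thus
$$\pi((g-\bar g)^2)\le C\Omega^{-7},\qquad\pi(|\nabla\bar g|^2)\le C\Omega^{-1}.$$
Applying Theorem 3 to $\bar g$ proves (19).

**Step 2. A period with constant $K$.** Markov kernels contract total variation, so the errors (19) add. In one call of Raise we have $\sum\delta\le C\log d\le Ck^{10}$ and $\sum\delta\ell^{-1/2}\le C\lambda_k^{-1/2}$. The call therefore contributes at most
$$C\Big(k^\kappa d^{-1/2}+1\{j>0\}\,k^7K^{-1/2}+k^{10-10^5}+d^{-2}\Big).$$

There are at most $Cd^\kappa$ calls in all, and at most two for each $k$. During the calls, $k>K^{1/40000}$. If $j>0$, then also $k\le K^{1/1000}$. The total error during the period is thus at most
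$$C\big(d^{-0.46}+K^{-0.49}+K^{-2}+d^{-1}\big)\le CK^{-0.46}.$$

**Step 3. A change of $K$.** Suppose that the current weighted law $\nu$ is within $K^{-0.45}$ of $\pi=\pi_{\omega,d-K}$. Let $R=\rho_{d-K'}/\rho_{d-K}$, so that $R\pi=\pi_{\omega,d-K'}$. By Lemma 1(b),
$$\|\min\{R,K^{2/5}\}\nu-R\pi\|_{TV}\le K^{2/5-0.45}+K^{-1/5}\pi(R^{3/2})\le CK^{-1/80}.\tag{20}$$
This is at most $C(K')^{-1/2}$. After the next period, the error is at most $C(K')^{-1/2}+C(K')^{-0.46}\le(K')^{-0.45}$, since $K'\ge k_0$ is large. The initial error is zero, so the theorem follows by induction. ∎

### Proof of Theorem 5

All probabilities refer to $\mu$. Write $k=k_0$, so that $k\le L$. Expand
$$\Phi(y)=r+Jy+\sum_{q\ge2}T_q(y),$$
where $T_q$ is homogeneous of degree $q$. The quantities $r$, $J$ and $(T_q)$ are independent.

**Step 1. Good pairs.** A soft equation has $\omega_i\ge\lambda_k\ge d/k^2$, so $|r_i|\le\eta k/\sqrt d$. Hard equations exist only if $p\le d^2$, and they contribute at most $d/\Omega$ to $\mathbb E|r|^2$. With probability $1-O(1/d)$, therefore,
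$$|r|^2\le2L^{-17}/d.\tag{21}$$

The law of $J$ is the Gaussian law tilted by $|\det J|$. It is invariant under left and right rotations. By the Wishart density, its singular values $s_1\le\dots\le s_d$ have the law of those of a $d\times(d+1)$ Gaussian matrix.

Delete $n\ge1$ rows of the latter matrix. Interlacing and the inverse Wishart mean give $\mathbb E\sum_{l>n}s_l^{-2}\le d/n$. Hence $\mathbb E\sum_{n<l\le2n}s_l^{-1}\le\sqrt d$. Also, $|J^{-1}v|$ has the law of $1/\chi_2$ for a fixed unit vector $v$. With an independent standard Gaussian vector $Z$, this gives $\mathbb Es_1^{-1}\le C\,\mathbb E|J^{-1}Z|\le C\sqrt d$. Summing over dyadic $n$, we find that with probability $1-O(1/\log d)$,
$$\sum_ls_l^{-1}\le\Sigma:=L^2\sqrt d.\tag{22}$$

Put $S_1=(JJ^T)^{-1/4}$ and $S_2=(J^TJ)^{-1/4}$. Then $O=S_1JS_2$ is orthogonal, and on (22) both $\|S_1\|_F^2$ and $\|S_2\|_F^2$ are at most $\Sigma$. Given $r$ and the singular values, the mean of $|S_1r|^2$ is then at most $\Sigma|r|^2/d$.

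Each component of $T_q$ is the symmetrization of a tensor with independent centered entries of variance $\binom{p_i}q/p_i\le p^{q-1}$. Given $J$, the symmetric tensor of $\tilde T_q(u)=S_1T_q(S_2u)$ thus has mean squared Frobenius norm at most $p^{q-1}\Sigma^{q+1}$.

By Markov's inequality, outside a further event of probability $O(1/L)$,
$$|S_1r|\le\beta,\qquad\|\tilde T_q\|_F\le\gamma^{q-1}\quad\text{for all }q\ge2,\tag{23}$$
where $\beta^2=2L^{-14}d^{-3/2}$ and $\gamma^2=2Lp\Sigma^3$. We call a pair *good* if (21)–(23) hold. Note that $\beta\gamma\le2L^{-3}$.

**Step 2. Convergence.** For $t\in[0,1]$ and $y=S_2u$, define
$$\tilde\Phi_t(u)=S_1\Big[\Phi(y)-t\big(r_i(1+|y|^2)^{p_i/2}\big)_{i\le d}\Big].$$
On the ball $|u|\le2\beta$ we have $|y|^2\le8L^{-12}/d\le1/p$. On that ball,
$$\|D\tilde\Phi_t(u)-O\|_{op}\le\sum_{q\ge2}q(2\beta\gamma)^{q-1}+C\Sigma p|r||y|\le\tfrac12.$$
Also $|\tilde\Phi_t(0)|\le\beta$. Thus $u\mapsto u-O^T\tilde\Phi_t(u)$ maps the ball to itself and contracts by $1/2$. Its fixed point $u_t$ is continuous in $t$, and $u_1=0$. For $t=0$ this iteration is exactly (2), which proves the convergence claim.

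Let $x_t$ be the normalization of $x+S_2u_t$. Then $x_1=x$, $x_0=X$ and $\Psi(x_t)=t\Psi(x)$. Since $D\tilde\Phi_t$ is invertible, $\Psi:\mathbb S^d\to\mathbb R^d$ is a local diffeomorphism at every $x_t$. By uniqueness of path lifting, $X$ and $\Psi(x)$ determine $x$. Hence $\Psi$ is injective on the set of good points that lead to a given zero.

**Step 3. Equal masses.** Let $\varphi$ be the density of $\Psi(x)$ under $\mu$. The Kac–Rice formula [2] gives
$$\mathbb E\#M=\mathrm{vol}(\mathbb S^d)(2\pi)^{-d/2}\,\mathbb E|\det\nabla\Psi(e_0)|,$$
with expectations under $\mathbb P$. Therefore, with $dx$ denoting surface measure,
$$\mu(d\Psi,dx)=\frac{\varphi(\Psi(x))\,e^{|\Psi(x)|^2/2}\,|\det\nabla\Psi(x)|}{\mathbb E\#M}\,\mathbb P(d\Psi)\,dx.$$
On good pairs, $|\Psi(x)|^2\le1/L$. By injectivity and a change of variables, for fixed $\Psi$ the good points leading to a given zero have mass at most $e^{1/L}/\mathbb E\#M$. The image measure is thus at most $e^{1/L}\pi^*$. Its total mass is at least $1-C/\log d$, so it is within $C/\log d$ of $\pi^*$. ∎

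### Proof of Theorem 6

First let $s=d$, and write $k=k_0$.

**Step 1. One trial.** The map $(\Psi_i,H_i)\mapsto(\tilde\Psi_i,G_i)$ is orthogonal. Hence $\tilde\Psi$ satisfies (K), $G$ is independent of $\tilde\Psi$ and of the annealing, and
$$\Psi_i=\sqrt{1-\epsilon_i^2}\,\tilde\Psi_i+\epsilon_iG_i\qquad(i>h).$$
Let $\mathbb P_G$ be the law of $G$. Given $(\tilde\Psi,x)$, the factor $w$ is a probability density with respect to $\mathbb P_G$. It makes the values $\Psi_i(x)/\epsilon_i$, $i>h$, independent and uniform on $[-\eta,\eta]$.

Put $\hat\pi=w\,(\pi_{\omega,d-K}\otimes\mathbb P_G)$. Because $w$ has conditional mean one, Theorem 4 gives
$$\|w\,(\nu\otimes\mathbb P_G)-\hat\pi\|_{TV}\le K^{-0.45}.$$

Under $\hat\pi$, the coefficients of $\Psi$ of positive order at $x$ have the law in Lemma 1(a). They are independent of all values at $x$. With $R=\rho_d/\rho_{d-K}$, the $(\Psi,x)$-marginal of $R\hat\pi$ is therefore $\mu$.

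Under $\hat\pi$ we also have $|G_i(x)|\le1+|z_i|$, where the $z_i=\tilde\Psi_i(x)/\epsilon_i$ are independent standard normal. The event $w>L^{11k}$ forces $\sum_{i>h}(1+|z_i|)^2\ge2k\log(L/2)$. By Chebyshev's inequality it has probability at most $C/k$, under both $\hat\pi$ and $R\hat\pi$.

Arguing as in (20), the $W^*$-weighted law of $(\Psi,x)$ is within $CK^{-1/80}+C/k\le Ck^{-1/80}$ of $\mu$. Let $\nu^*_\Psi$ be the $W^*$-weighted conditional law of the exact output of one trial. Theorem 5 and $k\ge(\log d)^{1/10}$ give
$$\mathbb E\Big\|\nu^*_\Psi-\frac{\mathrm{vol}_M}{\mathbb E\#M}\Big\|_{TV}\le C(\log d)^{-1/800}.\tag{24}$$

**Step 2. Repetition.** Let $a_\Psi$ be the total mass of $\nu^*_\Psi$. By (1) and (24), $\mathbb E|a_\Psi-1|\le C(\log d)^{-1/800}$. Given $\Psi$, the trials are IID. Each is accepted with probability $a_\Psi/(dL^{11k})$, and an accepted output has law $\nu^*_\Psi/a_\Psi$. If $a_\Psi\ge1/2$, all trials are rejected with probability at most $e^{-d/2}$. Hence
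$$\|\mathbb P(d\Psi)Q_\Psi(dx)-\pi^*\|_{TV}\le C(\log d)^{-1/800}.\tag{25}$$

**Step 3. The case $s<d$.** Condition on the original equations. At every point of $M$, the values of the added quadratic forms and their derivatives along $M$ have the same joint law. By the Kac–Rice formula, the expected counting measure of their common zeros on $M$ is a constant multiple of $\mathrm{vol}_M$. The constant depends only on $d-s$.

Integrating out the added equations therefore sends $\pi^*$ for the square system to $\pi^*$ for the original system. Thus (25) holds for every $s$. Together with (1), it gives the stated bound on $\mathbb E\|Q_\Psi-U_\Psi\|_{TV}$.

**Step 4. Running time.** We have $N\ge\binom{d+p}d\ge d^2/2$. A trial makes $d^{O(1)}$ Metropolis steps, each of cost $N^{O(1)}$.

If $p\le d^2$, then $N\ge2^{\min\{d,p\}}\ge2^{\sqrt p}$. Hence $L\le C(\log N)^3$ and $L^{11k_0}=N^{o(1)}$. If $p>d^2$, then $N\ge p^{d/2}$ and $L\le p^2$, so $L^{11d}\le N^{44}$. In both cases the number of trials is polynomial in $N$. Finally, $\lceil\log_2(1/\varepsilon)\rceil$ iterations of (2) give accuracy $\varepsilon$. ∎

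### Proof of Corollary 7

Let $\hat a,\hat b$ be the sample means of $lg$ and $l$, and let $a=U_\Psi(lg)$ and $b=U_\Psi(l)$. Since $|\hat a|\le\hat b$,
$$|\hat a/\hat b-a/b|\le(|\hat a-a|+|\hat b-b|)/b.$$
Each of the two differences has conditional mean at most $\|Q_\Psi-U_\Psi\|_{TV}+n^{-1/2}$. ∎
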